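\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\AZ}{{\mathcal A}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\WW}{{\mathcal W}}
\newcommand{\Lip}{{\rm Lip}}
\newcommand{\diam}{{\rm diam}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\supp}{{\rm supp}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\vphi}{{\varphi}}
\newcommand{\wh}[1]{{\widehat{#1}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Optimal matching in the critical dimension]{Optimal matching in the critical dimension, self-similar measures, and translation invariance}
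\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For a two-dimensional measure $\mu$ on $\R^d$, the general upper bound for the mean Kantorovich distance between $\mu$ and its empirical measure is $\log n/\sqrt n$, while the true order for the square is $\sqrt{\log n/n}$. We find the exact order for all self-similar measures with the open set condition. In the critical case it is $(\log n)^{1-k/4}/\sqrt n$, where $k\in\{0,1,2\}$ counts directions of local translation invariance. We also characterize the two-dimensional Ahlfors-David regular measures for which the general upper bound is attained.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the logarithmic factor that appears in the random matching problem for two-dimensional measures, and with its dependence on the geometry of the measure.

Let $\mu$ be a compactly supported probability measure on $\R^d$, let $X_1,\ldots,X_n$ be independent points with law $\mu$, and put $\mu_n=\frac1n\sum_i\delta_{X_i}$. The Kantorovich distance between $\mu_n$ and $\mu$ is
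$$W_1(\mu_n,\mu)=\sup\Bigl\{\int f\,d\mu_n-\int f\,d\mu:\ \Lip(f)\leq1\Bigr\},$$
and we write $\WW_n(\mu)=\EE\,W_1(\mu_n,\mu)$. The expected length of the shortest matching between two independent samples of size $n$ lies between $n\WW_n(\mu)$ and $2n\WW_n(\mu)$.

We call $\mu$ Ahlfors-David regular (AD regular) of dimension $s$ if
$$C_0^{-1}r^s\leq\mu(B(x,r))\leq C_0r^s\qquad\mbox{for $x\in\supp(\mu)$, $0<r\leq1$.}$$
For such measures, $\WW_n(\mu)$ has order $n^{-1/2}$ when $0<s<2$ and order $n^{-1/s}$ when $s>2$. The upper bounds come from a multiscale argument which goes back to Dudley \cite{Du}; see also \cite{BG}, \cite{FG}, \cite{WB}. In the critical dimension $s=2$ that argument gives
\begin{equation}\label{general}
\WW_n(\mu)\lesssim\frac{\log n}{\sqrt n}
\end{equation}
(see \cite{DFM} for a recent version). However, Ajtai, Koml\'os and Tusn\'ady \cite{AKT} proved that the order for Lebesgue measure on the square is $\sqrt{\log n/n}$. Their upper bound holds for all measures on the square \cite{BL}, and precise asymptotics are available in smooth two-dimensional settings \cite{AST}, \cite{AGGT}. In the opposite direction, Kloeckner \cite{Kl} observed that the order is $\log n/\sqrt n$ for the four corner Cantor set with the metric $|x-y|^{1/2}$. For general measures, Boedihardjo \cite{Bo} has described $\WW_n(\mu)$ in terms of quantization errors, up to a power of $\log n$. These results leave open the problem of finding the correct logarithmic factor for a singular measure of critical dimension in $\R^d$.

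Our first theorem solves this problem for self-similar measures. Consider a finite family of at least two similarities $S_i(x)=\rho_iO_ix+b_i$, with $0<\rho_i<1$ and $O_i$ orthogonal. We assume the open set condition: for some non-empty open set $U$, the sets $S_i(U)$ are disjoint and contained in $U$. Given weights $p_i>0$ with sum $1$, the associated self-similar measure is the unique probability measure with $\mu=\sum_ip_i\,S_{i\#}\mu$; see \cite{Hu}. Its support is the attractor $E$ of the family. Let $\beta>0$ be the solution of
$$\sum_i\rho_i\,p_i^{1-\beta}=1.$$
If $\mu$ is the normalized Hausdorff measure on $E$, then $\beta=1/\dim E$. The critical case is $\beta=1/2$. In this case the numbers
$$q_i=\rho_i\sqrt{p_i}$$
have sum $1$, and so they define a second self-similar measure $\nu$ on $E$. For the normalized Hausdorff measure on a set of dimension $2$ we have $\nu=\mu$.

Given a linear subspace $V\subset\R^d$, we say that a measure $\nu$ is \emph{$V$-invariant} in an open set $O$ if $\int\partial_v\vphi\,d\nu=0$ for all $v\in V$ and $\vphi\in C_c^\infty(O)$. The following result is proved in Section \ref{secself}.

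\begin{theorem}\label{teoself}
Let $\mu$ be a self-similar measure on $\R^d$ satisfying the open set condition. Then, for $n\geq2$,
$$\WW_n(\mu)\approx\begin{cases}
n^{-\beta}&\mbox{if $\beta<1/2$,}\\
n^{-1/2}(\log n)^{1-k/4}&\mbox{if $\beta=1/2$,}\\
n^{-1/2}&\mbox{if $\beta>1/2$,}
\end{cases}$$
with constants independent of $n$. Here $k$ is the largest dimension of a subspace $V$ such that $\nu$ is $V$-invariant in some open ball that meets $E$. One always has $k\in\{0,1,2\}$.
\end{theorem}

The two non-critical cases follow by standard arguments, and the content of the theorem is the critical one. All three values of $k$ occur. If $F\subset\R^2$ is the four corner Cantor set, then each of the sets
$$[0,1]^2,\qquad F\times[0,1],\qquad F\times F$$
is made of $16$ copies of itself with ratio $1/4$. For their natural measures, $\sqrt n\,\WW_n(\mu)$ has order
$$(\log n)^{1/2},\qquad(\log n)^{3/4},\qquad\log n,$$
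respectively. The exponent $3/4$ is familiar from the theorem of Leighton and Shor \cite{LS} on the \emph{longest} edge of a matching in the square. As far as we know, it has not been found before for the \emph{average} edge length.

Next we drop self-similarity. For a two-dimensional AD regular measure $\mu$, we measure the failure of invariance along a line in a ball by
$$\gamma(x,r)=\frac1{r^3}\,\inf_{|v|=1}\,\sup\Bigl\{\int\partial_v\vphi\,d\mu:\ \vphi\in C_c^\infty(B(x,r)),\ \|\nabla^2\vphi\|_\infty\leq1\Bigr\}.$$
These numbers are a variant of the coefficients $\alpha$ of Tolsa \cite{To}, which compare $\mu$ with flat measures by testing against Lipschitz functions supported in a ball. Here only the test functions $\partial_v\vphi$ are allowed, and so $\gamma(x,r)$ vanishes for every measure which is invariant along some line in $B(x,r)$, flat or not. We average over the scales seen by a sample of size $n$:
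$$\Gamma_n(\mu)=\frac1J\sum_{j=1}^J\int\gamma(x,2^{-j})\,d\mu(x),\qquad J=\lceil\tfrac12\log_2n\rceil.$$
In Section \ref{secad} we determine when \eqref{general} can be improved.

\begin{theorem}\label{teoad}
Let $\mu$ be a two-dimensional AD regular probability measure on $\R^d$. Along any sequence of integers $n\to\infty$, the following are equivalent:
\begin{itemize}
\item[(a)] $\WW_n(\mu)=o\bigl(\log n/\sqrt n\bigr)$.
\item[(b)] $\Gamma_n(\mu)\to0$.
\end{itemize}
In particular, $\WW_n(\mu)\approx\log n/\sqrt n$ if and only if $\liminf_{n\to\infty}\Gamma_n(\mu)>0$.
\end{theorem}

We do not obtain the exact order for an arbitrary AD regular measure satisfying (b).

Both theorems rest on the same two estimates. For the upper one, in Section \ref{secupper}, we replace the cubes of the usual multiscale argument by boxes which are $\sqrt{\log n}$ times longer in the invariant directions, and in these directions we use Dorronsoro's theorem \cite{Do} on affine approximation. Long thin boxes of this kind are also behind the exponent in \cite{LS}; see \cite{Ta} for other anisotropic matching theorems.

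For the lower estimate, in Section \ref{seclower}, we build a Lipschitz function scale by scale, adding bumps whose signs follow the fluctuations of the sample, as in \cite{AKT}. In the square, the gradients of the partial sums behave like a martingale, and this forces the bumps to have slope $(\log n)^{-1/2}$. In the directions in which the measure is not invariant, there are test functions whose gradient has non-zero mean. We use them to push the gradient back towards the origin at every scale, so that slopes of constant size become possible in those directions. A logarithmic barrier keeps the gradient in the unit ball. The freedom of Lipschitz functions in such directions is known, in a qualitative form, from the work of Alberti and Marchese \cite{AM}, although we will not need their results.

\section{Preliminaries}

We write $A\lesssim B$ if $A\leq CB$, and $A\approx B$ if $A\lesssim B\lesssim A$. In Sections \ref{secupper} and \ref{seclower} the constants depend only on $d$ and on a parameter $M$. Elsewhere they may depend on $\mu$ and on the similarities, but never on $n$. Balls are open, $\ell(I)$ is the side length of a cube $I$, $|I|$ is its volume, and $\|\sigma\|$ is the total variation of a measure $\sigma$. When a subspace $V$ of dimension $k$ is given, $P$ and $P_V$ are the orthogonal projections onto $V^\bot$ and $V$, and $\LL^k$ is Lebesgue measure on $V$. Lebesgue measure on $\{0\}$ is the unit mass.

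We set
$$\xi=\sqrt n\,(\mu_n-\mu),\qquad\xi(h)=\int h\,d\xi,\qquad\|\xi\|_*=\sup_{\Lip(f)\leq1}\xi(f).$$
Thus $\WW_n(\mu)=n^{-1/2}\,\EE\|\xi\|_*$. This is positive and finite for every $n$ in the situations that we consider, so it is enough to deal with large $n$.

\begin{lemma}\label{lemmom}
Let $h$ be a bounded Borel function.
\begin{itemize}
\item[(a)] $\EE\,\xi(h)^2\leq\|h\|_{L^2(\mu)}^2$.
\item[(b)] If $\mu(\{h\neq0\})\leq1/2$ and $\|h\|_\infty^2\leq An\|h\|_{L^2(\mu)}^2$, then
$$\EE|\xi(h)|\geq(6+16A)^{-1/2}\,\|h\|_{L^2(\mu)}.$$
\end{itemize}
\end{lemma}

\begin{proof}
We have $\EE\,\xi(h)^2=s^2$, where $s^2$ is the variance of $h$ with respect to $\mu$, and (a) follows. In (b), Cauchy-Schwarz gives $s^2\geq\frac12\|h\|^2_{L^2(\mu)}$. Hence
$$\EE\,\xi(h)^4\leq3s^4+4\|h\|_\infty^2s^2/n\leq(3+8A)s^4,$$
and it remains to use that $s^2\leq(\EE|\xi(h)|)^{2/3}(\EE\,\xi(h)^4)^{1/3}$.
\end{proof}

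For a cube $I\subset\R^k$, let $\Pi_I$ be the orthogonal projection of $L^2(I)$ onto the affine functions. It satisfies $\|\Pi_Ig\|_{L^\infty(I)}\lesssim|I|^{-1/2}\|g\|_{L^2(I)}$. Put
$$\Omega_g(I)^2=\frac1{\ell(I)^2|I|}\int_I|g-\Pi_Ig|^2.$$
We will use Dorronsoro's theorem \cite{Do} in the following standard form: if $g:\R^k\to\R$ is $1$-Lipschitz, then
\begin{equation}\label{dorr}
\sum_{I\subset[0,1)^k,\ I\ {\rm dyadic}}\Omega_g(I)^2\,|I|\leq C(k).
\end{equation}

\section{An upper estimate for measures spread along a subspace}\label{secupper}

\begin{proposition}\label{propupper}
Let $V\subset\R^d$ be a subspace of dimension $k\leq2$, let $J\geq1$ be an integer, and let $M\geq1$. Let $\tau$ be a finite measure and $\zeta$ a random signed measure, both carried by a ball $B(z,M)$, such that $\EE\,\zeta(h)^2\leq\int h^2d\tau$ for all bounded Borel functions $h$. Suppose that there is a measure $\sigma$ on $V^\bot$ with $\|\sigma\|\leq M$ and
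\begin{equation}\label{hypupper}
\tau(B(x,r))^{1/2}\leq M\,r^{k-1}\,\sigma(B(Px,Mr))\qquad\mbox{for $x\in\R^d$, $2^{-J}\leq r\leq1$.}
\end{equation}
Then
$$\EE\,\sup\bigl\{|\zeta(f)|:\ \Lip(f)\leq1,\ f(z)=0\bigr\}\lesssim J^{1-k/4}+J^{1/2}\,2^{-J}\,\EE\|\zeta\|.$$
\end{proposition}

\begin{proof}
We use coordinates $x=(t,y)\in V\times V^\bot=\R^k\times\R^{d-k}$. The ball $B(z,M)$ meets a bounded number of unit dyadic cubes, so we may restrict $\tau$ and $\zeta$ to one of them, say $T_0=[0,1)^d$. We add to $\sigma$ the Lebesgue measure on $[0,1)^{d-k}$, so that all the averages below are defined.

Let $\delta$ be the power of $2$ with $J^{-1/2}\leq\delta<2J^{-1/2}$. For $0\leq j\leq J$ set
$$r_j=2^{-j},\qquad L_j=\min(1,r_j/\delta),\qquad\delta_j=r_j/L_j=\max(r_j,\delta).$$
Let $\TT_j$ be the partition of $T_0$ into boxes $T=I\times R$, where $I\subset V$ and $R\subset V^\bot$ are dyadic cubes with $\ell(I)=L_j$ and $\ell(R)=r_j$. Denote by $R^*$ the $Mr_j$-neighborhood of $R$, and put $m(T)=|I|\,\sigma(R^*)$. The sets $R^*$ of one generation have bounded overlap. Moreover, $T$ is the union of $\delta_j^{-k}$ cubes of side $r_j$, each of $\tau$-measure $\lesssim r_j^{2k-2}\sigma(R^*)^2$, by \eqref{hypupper}. Therefore
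\begin{equation}\label{boxes}
\sum_{T\in\TT_j}m(T)\lesssim1,\qquad r_j^2\,\tau(T)\lesssim\delta_j^k\,m(T)^2\quad\mbox{for $T\in\TT_j$.}
\end{equation}
Let $e_0=1$ and $e_i(t)=(t_i-c_i)/\ell(I)$ for $1\leq i\leq k$, where $c$ is the center of $I$, and set $Z_T=\sum_{i=0}^k|\zeta(e_i\chi_T)|$. Then $\EE Z_T^2\lesssim\tau(T)$, and every affine function $g$ of $t$ satisfies
\begin{equation}\label{affine}
|\zeta(g\chi_T)|\lesssim\|g\|_{L^\infty(I)}\,Z_T.
\end{equation}

Take $f$ as in the statement and write $f_y=f(\cdot,y)$. On $T=I\times R$ we approximate $f$ by the affine function
$$f_T(t)=\frac1{\sigma(R^*)}\int_{R^*}\Pi_If_y(t)\,d\sigma(y).$$
We have $|f_{T_0}|\lesssim1$ on $T_0$, and $|f-f_T|\lesssim L_J$ on each $T\in\TT_J$.

Let $T\in\TT_j$, with $j\geq1$, and let $\wh T=\wh I\times\wh R\in\TT_{j-1}$ be the box containing it. For $y\in R^*$ and $y'\in\wh R^*$,
$$\|\Pi_{\wh I}f_y-\Pi_{\wh I}f_{y'}\|_{L^\infty(I)}\lesssim r_j,\qquad
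\|\Pi_If_y-\Pi_{\wh I}f_y\|_{L^\infty(I)}\lesssim L_j\,\Omega_{f_y}(\wh I).$$
The second difference vanishes if $I=\wh I$, which is always the case when $k=0$. Put $\omega_T=0$ if $I=\wh I$, and otherwise
$$\omega_T^2=\frac1{\sigma(R^*)}\int_{R^*}\Omega_{f_y}(\wh I)^2\,d\sigma(y).$$
It follows that $\|f_T-f_{\wh T}\|_{L^\infty(I)}\lesssim r_j(1+\omega_T/\delta)$. Each pair $I\neq\wh I$ occurs in only one generation. So, applying \eqref{dorr} to each $f_y$ and integrating with respect to $\sigma$, we get
$$\sum_{j=1}^J\sum_{T\in\TT_j}\omega_T^2\,m(T)\lesssim1.$$
Now we write $f$ as a telescoping sum. By \eqref{affine} and Cauchy-Schwarz,
\begin{align*}
|\zeta(f)|&\lesssim Z_{T_0}+\sum_{j=1}^J\sum_{T\in\TT_j}r_j\Bigl(1+\frac{\omega_T}\delta\Bigr)Z_T+L_J\|\zeta\|\\
&\lesssim Z_{T_0}+(J+\delta^{-2})^{1/2}\biggl(\sum_{j=1}^J\sum_{T\in\TT_j}\frac{r_j^2Z_T^2}{m(T)}\biggr)^{1/2}+L_J\|\zeta\|.
\end{align*}
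The last expression does not depend on $f$. By \eqref{boxes}, $\EE Z_{T_0}\lesssim1$, and the expectation of the double sum is
$$\lesssim\sum_{j=1}^J\delta_j^k\lesssim1+J\delta^k\lesssim J^{1-k/2},$$
because $k\leq2$. Since $\delta^{-2}\leq J$ and $L_J\leq J^{1/2}2^{-J}$, the proposition follows.
\end{proof}

\section{Construction of Lipschitz test functions}\label{seclower}

\subsection{Admissible systems}

Fix a probability measure $\nu$ on $\R^d$, a subspace $V$, an integer $K\geq1$, and numbers $r_0>0$ and $M\geq1$. In this section we write
$$r_j=4^{-j}r_0,\qquad\delta=K^{-1/2},\qquad\|x\|_\delta=|Px|+\delta\,|P_Vx|.$$
Let $\AZ$ be the disjoint union of finite, possibly empty, index sets $\AZ_1,\ldots,\AZ_K$. Suppose that to each $a\in\AZ$ we attach a point $x_a$, a Borel set $E_a$ with $m_a:=\nu(E_a)>0$, and a pair $h_a=(\psi_a,\phi_a)$ of compactly supported smooth functions $\psi_a:\R^d\to\R$ and $\phi_a:\R^d\to V^\bot$.

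\begin{definition}\label{defadm}
Such a system is \emph{admissible} if the following holds for $1\leq j\leq K$.
\begin{itemize}
\item[(i)] The sets $E_a$, $a\in\AZ_j$, are disjoint. Both $E_a$ and $\supp(h_a)$ are contained in $T_a:=\{x:\|x-x_a\|_\delta\leq Mr_j\}$.
\item[(ii)] For $i=0,1,2$ and all vectors $e_1,\ldots,e_i$, we have everywhere
$$\sum_{a\in\AZ_j}|\partial_{e_1}\cdots\partial_{e_i}h_a|\leq M\,r_j^{1-i}\,\|e_1\|_\delta\cdots\|e_i\|_\delta.$$
\item[(iii)] For $a\in\AZ_j$ and $v\in V^\bot$,
$$\int\nabla\psi_a\,d\nu=0,\qquad\int\nabla(v\cdot\phi_a)\,d\nu=m_a\,v.$$
\item[(iv)] The measure $\nu$ is $V$-invariant in an open set which contains the supports of all the functions $h_a$.
\end{itemize}
\end{definition}

The functions $\psi_a$ will detect the fluctuations of the sample, and the functions $\phi_a$ will correct the gradient. The next lemma is deterministic.

\begin{lemma}\label{lemconstr}
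There is $\lambda_0=\lambda_0(M)>0$ with the following property. Given an admissible system, signs $c_a=\pm1$, and $0<\lambda\leq\lambda_0$, there are vectors $g_a\in\R^d$ with $|g_a|<1$ such that the function
$$f=\lambda\sum_{a\in\AZ}(1-|g_a|^2)\,(c_a\psi_a-g_a\cdot\phi_a)$$
is $1$-Lipschitz, and
\begin{equation}\label{smallg}
\sum_{a\in\AZ}m_a\,|g_a|^2\lesssim\lambda K.
\end{equation}
\end{lemma}

\begin{proof}
We define functions $f_0=0,f_1,\ldots,f_K=f$ recursively, and we write $G_j=\nabla f_j$ and $s_j=1-|G_j|^2$. Given $f_{j-1}$, for $a\in\AZ_j$ we put
$$g_a=G_{j-1}(x_a),\qquad s_a=1-|g_a|^2,\qquad b_a=c_a\psi_a-g_a\cdot\phi_a,$$
and then
$$u_j=\lambda\sum_{a\in\AZ_j}s_a\,b_a,\qquad f_j=f_{j-1}+u_j.$$

\medskip\noindent\emph{The Lipschitz bound.}
Let $A=32M$. We show by induction that, everywhere in $\R^d$ and for every vector $e$,
\begin{equation}\label{induct}
s_j>0,\qquad|\partial_eG_j|\leq A\lambda\,s_j\,\frac{\|e\|_\delta}{r_j}.
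\end{equation}
This is trivial for $j=0$. Assume it for $j-1$. Then $|\partial_e\log s_{j-1}|\leq2A\lambda\|e\|_\delta/r_{j-1}$. Integrating along the segment from $x_a$ to $x$, we obtain
\begin{equation}\label{frozen}
\Bigl|\log\frac{s_{j-1}(x)}{s_a}\Bigr|\leq\frac{AM\lambda}2,\qquad|G_{j-1}(x)-g_a|\leq\frac{AM\lambda}4\qquad\mbox{for $x\in T_a$, $a\in\AZ_j$.}
\end{equation}
If $\lambda_0$ is small, then $s_a\leq2s_{j-1}$ on $T_a$. By (i) and (ii), for $i=0,1,2$,
\begin{equation}\label{deru}
|\partial_{e_1}\cdots\partial_{e_i}u_j|\leq4M\lambda\,s_{j-1}\,r_j^{1-i}\,\|e_1\|_\delta\cdots\|e_i\|_\delta.
\end{equation}
As $\|e\|_\delta\leq2|e|$, we get $|\nabla u_j|\leq8M\lambda s_{j-1}$ and $|\partial_e\nabla u_j|\leq8M\lambda s_{j-1}\|e\|_\delta/r_j$. Now
\begin{equation}\label{slack}
s_j=s_{j-1}(1-z_j),\qquad\mbox{where}\quad z_j=\frac{2\,G_{j-1}\cdot\nabla u_j+|\nabla u_j|^2}{s_{j-1}}.
\end{equation}
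We have $|z_j|\leq16M\lambda+64M^2\lambda^2\leq1/2$ if $\lambda_0$ is small. Hence $s_j\geq s_{j-1}/2>0$, and
$$|\partial_eG_j|\leq\Bigl(\frac A4+8M\Bigr)\lambda\,s_{j-1}\frac{\|e\|_\delta}{r_j}\leq A\lambda\,s_j\frac{\|e\|_\delta}{r_j}.$$
This proves \eqref{induct}. In particular, $|g_a|<1$ and $f$ is $1$-Lipschitz.

\medskip\noindent\emph{Estimate of $Pg_a$.}
We use the inequality $-\log(1-z)\leq z+z^2$ for $|z|\leq1/2$. By \eqref{frozen}, on $T_a$ the vector $s_aG_{j-1}/s_{j-1}$ differs from $g_a$ by at most $C\lambda$. Since $\sum_{a\in\AZ_j}|\nabla b_a|\lesssim1$, from \eqref{slack} we deduce that
$$\log\frac{s_{j-1}}{s_j}\leq\frac{2\,G_{j-1}\cdot\nabla u_j}{s_{j-1}}+C\lambda^2\leq2\lambda\sum_{a\in\AZ_j}g_a\cdot\nabla b_a+C\lambda^2.$$
By (iii), $\int\nabla b_a\,d\nu=-m_aPg_a$. We integrate with respect to $\nu$ and sum over $j$:
$$0\leq\int\log\frac1{s_K}\,d\nu\leq-2\lambda\sum_{a\in\AZ}m_a|Pg_a|^2+C\lambda^2K.$$
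Thus
\begin{equation}\label{transv}
\sum_{a\in\AZ}m_a|Pg_a|^2\lesssim\lambda K.
\end{equation}

\medskip\noindent\emph{Estimate of $P_Vg_a$.}
In the directions of $V$ the increments are almost orthogonal. Indeed, let $v\in V$ be a unit vector. By \eqref{deru},
$$|u_j|\lesssim\lambda r_j,\qquad|\partial_vu_j|\lesssim\lambda\delta,\qquad|\partial_v^2f_{j-1}|\lesssim\sum_{1\leq i<j}\frac{\lambda\delta^2}{r_i}\lesssim\frac{\lambda\delta^2}{r_j}.$$
By (iv), $\int\partial_v(u_j\,\partial_vf_{j-1})\,d\nu=0$, and so
$$\int(\partial_vf_j)^2d\nu-\int(\partial_vf_{j-1})^2d\nu=\int\bigl((\partial_vu_j)^2-2u_j\,\partial_v^2f_{j-1}\bigr)\,d\nu\lesssim\lambda^2\delta^2.$$
Since $K\delta^2=1$, it follows that $\int|P_VG_j|^2d\nu\lesssim\lambda^2$ for all $j\leq K$. By (i) and \eqref{frozen},
$$\sum_{a\in\AZ_j}m_a|P_Vg_a|^2\leq2\sum_{a\in\AZ_j}\int_{E_a}|P_VG_{j-1}|^2d\nu+C\lambda^2\lesssim\lambda^2.$$
Summing over $j$ and adding \eqref{transv}, we obtain \eqref{smallg}.
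\end{proof}

\subsection{The lower estimate}

In the next statement the sample has law $\mu$, which may be different from $\nu$.

\begin{proposition}\label{proplower}
Consider an admissible system with $\sum_{a\in\AZ}m_a\geq K/M$. Suppose that, for some $\kappa>0$ and all $a\in\AZ$,
\begin{equation}\label{hyplower}
\|h_a\|_{L^2(\mu)}\leq M\kappa\,m_a,\qquad\EE|\xi(\psi_a)|\geq\kappa\,m_a/M.
\end{equation}
Then $\EE\|\xi\|_*\gtrsim\kappa K$.
\end{proposition}

\begin{proof}
For each realization of the sample, apply Lemma \ref{lemconstr} with signs such that $c_a\xi(\psi_a)=|\xi(\psi_a)|$. By Cauchy-Schwarz and \eqref{smallg},
\begin{align*}
\lambda^{-1}\|\xi\|_*\geq\lambda^{-1}\xi(f)&\geq\sum_a|\xi(\psi_a)|-2\sum_a|g_a|\,|\xi(h_a)|\\
&\geq\sum_a|\xi(\psi_a)|-C(\lambda K)^{1/2}\Bigl(\sum_a\frac{|\xi(h_a)|^2}{m_a}\Bigr)^{1/2}.
\end{align*}
We take expectations, using Lemma \ref{lemmom}(a), \eqref{hyplower}, and $K/M\leq\sum_am_a\leq K$. This gives
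$$\lambda^{-1}\,\EE\|\xi\|_*\geq\bigl(M^{-2}-C\lambda^{1/2}\bigr)\,\kappa K.$$
It remains to choose $\lambda$ small enough in terms of $M$ and $d$.
\end{proof}

\section{Self-similar measures: proof of Theorem \ref{teoself}}\label{secself}

\subsection{Elementary properties}

By a theorem of Schief \cite{Sc}, the set $U$ in the open set condition can be chosen so that $U\cap E\neq\varnothing$. Intersecting it with $\{x:\dist(x,E)<1\}$, we may also assume that it is bounded. We fix $z\in U\cap E$.

For a finite word $w=i_1\ldots i_l$ we write $S_w=S_{i_1}\circ\cdots\circ S_{i_l}$, and we denote by $\rho_w$, $p_w$, $O_w$ the corresponding products. We also put $U_w=S_w(U)$ and $x_w=S_w(z)$.

There is a word $u$ with $S_u(E)\subset U$. Almost every infinite word, for the product measure with weights $p_i$, contains $u$ as a block, and then the point that it codes belongs to $U$. Hence $\mu(U)=1$. Since the sets $U_w$ with $w$ of a given length are disjoint, it follows that
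\begin{equation}\label{restr}
\mu_{|U_w}=p_w\,S_{w\#}\mu.
\end{equation}
In the critical case the same holds for $\nu$, with $q_w=\rho_w\sqrt{p_w}$ in place of $p_w$.

For $0<r\leq1$, let $\Lambda(r)$ be the family of minimal words with $\rho_w\leq r$. For $w\in\Lambda(r)$ we have $\rho_w\approx r$, and the sets $U_w$ are disjoint and cover almost all of $E$, for both measures. Each of them has diameter $\approx r$ and contains a ball of radius $\approx r$. So a ball of radius $Ar$, with $A\geq1$, meets $\lesssim A^d$ of them.

\subsection{The non-critical cases}

We approximate a $1$-Lipschitz function $f$ by $f(x_w)$ on $U_w$ and telescope over the length of $w$. This gives $W_1(\mu_n,\mu)\lesssim\sum_w\rho_w|\mu_n(U_w)-p_w|$ almost surely, and thus
$$\WW_n(\mu)\lesssim\sum_w\rho_w\min\bigl(p_w,\sqrt{p_w/n}\bigr).$$
The numbers $\rho_wp_w^{1-\beta}$ are the masses of the cylinders for a product probability measure. Every infinite word has a bounded number of prefixes with $2^{-l-1}<p_w\leq2^{-l}$, so the sum of $\rho_wp_w^{1-\beta}$ over the words in this range is $\lesssim1$. Therefore
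$$\WW_n(\mu)\lesssim\sum_{l\geq0}\min\bigl(2^{-l\beta},\,2^{l(1/2-\beta)}n^{-1/2}\bigr),$$
which yields the upper estimates for $\beta\neq1/2$.

The bound $\WW_n(\mu)\gtrsim n^{-1/2}$ follows from the central limit theorem, applied to a coordinate function which is not constant on $E$. Finally, consider the minimal words with $p_w\leq1/(2n)$. They satisfy $p_w\approx1/n$ and $\sum\rho_wp_w^{1-\beta}=1$, and each $U_w$ is free of sample points with probability at least $1/2$. Let $f$ be the distance to the complement of the union of the free sets $U_w$. It vanishes on the sample, and $\int_{U_w}f\,d\mu\gtrsim\rho_wp_w$ if $U_w$ is free, by \eqref{restr}. Hence $\WW_n(\mu)\gtrsim\sum\rho_wp_w\approx n^{-\beta}$.

\subsection{The invariant subspace and the upper estimate}

From now on $\beta=1/2$. Let
$$V=\Bigl\{v\in\R^d:\ \int\partial_v\vphi\,d\nu=0\ \mbox{ for all }\vphi\in C_c^\infty(U)\Bigr\}.$$

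\begin{lemma}\label{lemV}
The subspace $V$ has the following properties.
\begin{itemize}
\item[(a)] $O_wV=V$ for every word $w$, and $\dim V$ is the number $k$ in Theorem \ref{teoself}.
\item[(b)] There is a finite measure $\sigma$ on $V^\bot$ such that $\nu\leq\LL^k\times\sigma$. Moreover, $k\leq2$.
\item[(c)] There are $\psi\in C_c^\infty(U)$ and $\phi\in C_c^\infty(U;V^\bot)$ such that
$$\int\psi\,d\nu=1,\qquad\int\nabla\psi\,d\nu=0,\qquad\int\nabla(v\cdot\phi)\,d\nu=v\quad\mbox{for $v\in V^\bot$.}$$
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{restr} for $\nu$, if $\vphi\in C_c^\infty(U)$, $c\in\R$ and $v\in\R^d$, then
\begin{equation}\label{rescale}
\int(c+\partial_v)(\vphi\circ S_w^{-1})\,d\nu=\frac{q_w}{\rho_w}\int\bigl(c\rho_w\,\vphi+\partial_{O_w^{-1}v}\vphi\bigr)\,d\nu.
\end{equation}
Taking $c=0$, we see that if $\nu$ is $V'$-invariant in $U_w$, then $O_w^{-1}V'\subset V$. With $V'=V$ this gives $O_wV=V$. Every open ball that meets $E$ contains some $U_w$, and so $k\leq\dim V$. The opposite inequality follows by considering a small ball centered at $z$. This proves (a).

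To prove (b), take balls $B_1\subset V$ and $B_2\subset V^\bot$ with $z\in B_1\times B_2\subset U$. By invariance, $\nu$ coincides on $B_1\times B_2$ with $\LL^k\times\sigma_0$, for some finite measure $\sigma_0$. Choose $w$ with $U_w\subset B_1\times B_2$. Then $q_wS_{w\#}\nu\leq\LL^k\times\sigma_0$. Since $O_w$ preserves $V$ and $V^\bot$, the first assertion follows by applying $S_w^{-1}$. It implies that $q_u=\nu(U_u)\lesssim\rho_u^k$ for all words $u$. Hence
$$1=\sum_{u\in\Lambda(r)}p_u=\sum_{u\in\Lambda(r)}\frac{q_u^2}{\rho_u^2}\lesssim r^{k-2}\sum_{u\in\Lambda(r)}q_u=r^{k-2}$$
for $0<r\leq1$, and thus $k\leq2$.

For (c) it suffices to show that the linear map $\vphi\mapsto\bigl(\int\vphi\,d\nu,\int\nabla\vphi\,d\nu\bigr)$, from $C_c^\infty(U)$ to $\R\times V^\bot$, is onto. Let $(c,v)\in\R\times V^\bot$ be orthogonal to its range. Then the right side of \eqref{rescale} vanishes for all $\vphi$ and $w$. Take a sequence of words such that $\rho_w\to0$ and $O_w^{-1}v$ converges to some $v'$. In the limit we obtain $v'\in V$. On the other hand, $v'\in V^\bot$ and $|v'|=|v|$. So $v=0$, and then $c=0$ because $\nu(U)>0$.
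\end{proof}

Put $C_1=1+\diam(U)$. Summing over the words $w\in\Lambda(r)$ such that $U_w$ meets $B(x,r)$, we get
\begin{equation}\label{munu}
\mu(B(x,r))^{1/2}\leq\sum p_w^{1/2}\lesssim\frac1r\sum q_w\leq\frac{\nu(B(x,C_1r))}r\qquad\mbox{for $x\in\R^d$, $0<r\leq1$.}
\end{equation}
Together with Lemma \ref{lemV}(b), this shows that \eqref{hypupper} holds for $\tau=\mu$ and all $0<r\leq1$, with $M$ large enough. We apply Proposition \ref{propupper} with $\zeta=\xi$ and $J=\lceil\log_2n\rceil$. As $\xi(1)=0$ and $\|\xi\|\leq2\sqrt n$, we conclude that
$$\EE\|\xi\|_*\lesssim(\log n)^{1-k/4}.$$

\subsection{The lower estimate in the critical case}

We will construct an admissible system for $\nu$ and $V$. Let $K=\lfloor c_0\log n\rfloor$, and for $1\leq j\leq K$ set
$$r_j=4^{-K-j},\qquad\delta=K^{-1/2},\qquad L_j=r_j/\delta.$$
The words in $\Lambda(r_j)$ have length $\lesssim K$. So we can fix $c_0>0$ so small that all of them satisfy $p_w\geq1/n$. Fix also $r_*>0$ with $B(z,2r_*)\subset U$. We assume that $n$ is so large that $L_j+C_1^2r_j<\min(r_*,1)$ for all $j$.

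Let $\AZ_j$ be the set of pairs $a=(j,w)$, with $w\in\Lambda(r_j)$, such that
\begin{equation}\label{good}
U_w\subset B(z,r_*)\qquad\mbox{and}\qquad\nu(B(x_w,C_1^2r_j))\leq C_2\,q_w.
\end{equation}
We put $x_a=x_w$ and $E_a=U_w$, so that $m_a=q_w$. The balls $B(x_w,C_1^2r_j)$, $w\in\Lambda(r_j)$, have bounded overlap. Hence the sum of $q_w$ over the words which fail the second condition is at most $C/C_2$. If $C_2$ is a large constant, then for large $n$
$$\sum_{a\in\AZ_j}m_a\geq\nu(B(z,r_*/2))-C/C_2\gtrsim1.$$

Let $\theta\geq0$ be a smooth function on $V$ with integral $1$, supported in the unit ball. We average along $V$ by means of the operator
$$H_jg(x)=\int_Vg(x-L_jt)\,\theta(t)\,d\LL^k(t),$$
which is the identity if $k=0$. With $\psi$ and $\phi$ as in Lemma \ref{lemV}(c), we define
$$\psi_a=H_j\bigl(\rho_w\,\psi\circ S_w^{-1}\bigr),\qquad\phi_a=H_j\bigl(\rho_w\,O_w\phi\circ S_w^{-1}\bigr).$$
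These functions are supported in
$$D_a=\{x+t:\ x\in U_w,\ t\in V,\ |t|\leq L_j\}\subset B(z,2r_*).$$

\begin{claim}
This system is admissible, with $M$ independent of $n$.
\end{claim}

\begin{proof}
Conditions (i) and (iv) of Definition \ref{defadm} are clear. In (ii), we let the derivatives in the directions of $V$ fall on $\theta$, and each gives a factor $1/L_j=\delta/r_j$. The derivatives in the directions of $V^\bot$ fall on $\psi\circ S_w^{-1}$ or $\phi\circ S_w^{-1}$, and each gives a factor $\lesssim1/r_j$. Then we sum over $a$ under the integral sign, using that the sets $U_w$ are disjoint.

For (iii), let $g\in C_c^\infty(U_w)$. All the translates of $g$ which occur in $H_jg$ are supported in $B(z,2r_*)$, where $\nu$ is $V$-invariant. Thus $\int H_jg\,d\nu=\int g\,d\nu$. As $H_j$ commutes with derivatives, (iii) follows from \eqref{restr} for $\nu$ and Lemma \ref{lemV}(a),(c).
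\end{proof}

The last argument also shows that
\begin{equation}\label{meanpsi}
\int\psi_a\,d\nu=\rho_w\,q_w.
\end{equation}
Next we have to estimate $h_a$ in $L^2(\mu)$. Notice that $\mu$ and $\nu$ may be mutually singular.

\begin{claim}\label{claimL2}
For $a=(j,w)\in\AZ$, we have $\|\psi_a\|_{L^2(\mu)}\approx\|h_a\|_{L^2(\mu)}\approx\delta^{k/2}q_w$.
\end{claim}

\begin{proof}
Write $r=r_j$. For each $x$, the set of $t\in V$ with $x-L_jt\in U_w$ has measure $\lesssim\delta^k$. Hence
\begin{equation}\label{suph}
|h_a|\lesssim r\delta^k,\qquad|\nabla h_a|\lesssim\delta^k.
\end{equation}
The set $D_a$ is covered by $\lesssim\delta^{-k}$ balls $B(x_w+t,C_1r)$, with $t\in V$ and $|t|\leq L_j$. By invariance and \eqref{good},
$$\nu(B(x_w+t,C_1^2r))=\nu(B(x_w,C_1^2r))\lesssim q_w.$$
Using also \eqref{munu}, we obtain
\begin{equation}\label{tube}
\nu(D_a)\lesssim\delta^{-k}q_w,\qquad\mu(D_a)\lesssim\delta^{-k}r^{-2}q_w^2.
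\end{equation}
The estimate $\|h_a\|_{L^2(\mu)}\lesssim\delta^{k/2}q_w$ follows from \eqref{suph} and \eqref{tube}.

For the lower bound, take $0<\ve<1$, and let $\Lambda'$ be the family of words $u\in\Lambda(\ve r)$ such that $U_u$ meets $D_a$. Then $\#\Lambda'\lesssim\ve^{-d}\delta^{-k}$. Put $t_u=\inf_{U_u}|\psi_a|$. By \eqref{suph}, $|\psi_a|\leq t_u+C\ve r\delta^k$ on $U_u$. From \eqref{meanpsi}, \eqref{tube}, and $q_u\leq r\sqrt{p_u}$, we get
\begin{align*}
\rho_wq_w&\leq\sum_{u\in\Lambda'}t_u\,q_u+C\ve r\delta^k\,\nu(D_a)\\
&\leq r\sum_{u\in\Lambda'}t_u\sqrt{p_u}+C\ve rq_w
\leq r\,(\#\Lambda')^{1/2}\,\|\psi_a\|_{L^2(\mu)}+C\ve rq_w,
\end{align*}
with $C$ independent of $\ve$. Since $\rho_w\approx r$, the last term is absorbed by the left side if $\ve$ is a small constant. Thus $\|\psi_a\|_{L^2(\mu)}\gtrsim\delta^{k/2}q_w$.
\end{proof}

Now we check the assumptions of Lemma \ref{lemmom}(b) for $\psi_a$. The set $D_a$ has diameter $\lesssim L_j\leq2^{-K}$, so $\mu(D_a)\lesssim\max_{u\in\Lambda(2^{-K})}p_u$, and thus $\mu(D_a)\leq1/2$ for large $n$. Moreover, since $np_w\geq1$,
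$$\|\psi_a\|_\infty^2\lesssim r_j^2\delta^{2k}\lesssim n\,\delta^k\rho_w^2\,p_w=n\,\delta^kq_w^2\approx n\,\|\psi_a\|_{L^2(\mu)}^2.$$
By that lemma and Claim \ref{claimL2}, \eqref{hyplower} holds with $\kappa=\delta^{k/2}=K^{-k/4}$, if $M$ is large enough. Proposition \ref{proplower} gives
$$\EE\|\xi\|_*\gtrsim K^{1-k/4}\approx(\log n)^{1-k/4},$$
and the proof of Theorem \ref{teoself} is complete. \qed

\section{Estimates in terms of the coefficients $\gamma$: proof of Theorem \ref{teoad}}\label{secad}

In this section $\mu$ is AD regular of dimension $2$, $E=\supp(\mu)$, and $J=\lceil\frac12\log_2n\rceil$. The definition of $\gamma(x,r)$ makes sense for all $x\in\R^d$ and $r>0$. It is continuous in $x$, and we have
\begin{equation}\label{gammaprop}
\gamma(x,r)\lesssim1,\qquad r^3\gamma(x,r)\leq(r')^3\gamma(x',r')\quad\mbox{if $B(x,r)\subset B(x',r')$.}
\end{equation}
A dilation by a fixed power of $2$ changes $\Gamma_n(\mu)$ only by a constant factor and an error $O(1/J)$. So we may assume that $E\subset[0,1)^d$.

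\subsection{Proof of (a) $\Rightarrow$ (b)}

It is enough to show that for each $\ve>0$ there is $c(\ve)>0$ such that, for large $n$,
\begin{equation}\label{adlower}
\Gamma_n(\mu)\geq\ve\quad\Longrightarrow\quad\EE\|\xi\|_*\geq c(\ve)\,J.
\end{equation}
Assume that $\Gamma_n(\mu)\geq\ve$, and let $F_j=\{x\in E:\gamma(x,2^{-j})>\ve/2\}$. Since $\gamma$ is bounded, $\sum_{j=1}^J\mu(F_j)\gtrsim\ve J$. We discard a bounded number of initial indices, so that all balls of radius $2^{-j}$ have measure at most $1/2$. Among the remaining indices we keep either the even or the odd ones, in such a way that still $\sum_j\mu(F_j)\gtrsim\ve J$.

For each index $j$ which has been kept, write $r=2^{-j}$ and take a maximal $2r$-separated subset $\{x_a\}$ of $F_j$. The balls $E_a=B(x_a,r)$ are disjoint, $m_a=\mu(E_a)\approx r^2$, and $\sum_am_a\gtrsim\mu(F_j)$. The set
$$\Bigl\{r^{-3}\int\nabla\vphi\,d\mu:\ \vphi\in C_c^\infty(E_a),\ \|\nabla^2\vphi\|_\infty\leq1\Bigr\}\subset\R^d$$
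is convex, and its support function is at least $\gamma(x_a,r)>\ve/2$ on the unit sphere. So it contains the closed ball of radius $\ve/2$ centered at the origin. Applying this to each coordinate vector, we find $\phi_a\in C_c^\infty(E_a;\R^d)$ such that
$$\int\nabla(v\cdot\phi_a)\,d\mu=m_av\quad\mbox{for $v\in\R^d$,}\qquad\|\nabla^2\phi_a\|_\infty\lesssim\frac1{\ve r}.$$

By AD regularity, $E_a$ contains $d+1$ disjoint balls of radius $\approx r$ centered on $E$. In each of them take a smooth bump function with values in $[0,r]$, equal to $r$ on the concentric ball of half the radius, and with second derivatives $\lesssim1/r$. Some linear combination $\psi_a$ of these $d+1$ functions, with a unit vector of coefficients, satisfies $\int\nabla\psi_a\,d\mu=0$. We have $\|\psi_a\|_\infty\leq r$ and $\|\psi_a\|_{L^2(\mu)}\approx r^2$. As $nr^2\geq1/4$, Lemma \ref{lemmom}(b) gives $\EE|\xi(\psi_a)|\gtrsim m_a$.

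The scales which have been kept form a progression of ratio $1/4$ and length $K\approx J$, and at each scale the supports are disjoint. So we have an admissible system with $\nu=\mu$ and $V=\{0\}$. It satisfies the assumptions of Proposition \ref{proplower} with $\kappa=1$ and with $M$ depending only on $\ve$ and $\mu$. This proves \eqref{adlower}.

\subsection{Proof of (b) $\Rightarrow$ (a)}

Let $\DD_j$ be the family of dyadic cubes of side $2^{-j}$ with positive measure. By AD regularity, $\sum_{Q\in\DD_j}\ell(Q)^2\lesssim1$. Denote by $z_Q$ the center of $Q$, and for a function $f$ put $f_j=\sum_{Q\in\DD_j}f(z_Q)\chi_Q$.

Fix an integer $N\geq1$. The implicit constants below do not depend on $N$. For $Q\in\DD_j$, set
$$Y_Q=\sup_{\Lip(f)\leq1}\bigl|\xi\bigl(\chi_Q\,(f_{j+N}-f_j)\bigr)\bigr|.$$
If $f$ is $1$-Lipschitz, then $\xi(f_0)=0$, and $|\xi(f-f_j)|\lesssim2^{-j}\sqrt n\leq1$ for $j\geq J$. Therefore
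\begin{equation}\label{blocks}
\|\xi\|_*\lesssim1+\sum_{0\leq j<J,\ N|j}\ \sum_{Q\in\DD_j}Y_Q.
\end{equation}
A cube $Q\in\DD_j$ contains $\lesssim4^N$ cubes $R\in\DD_{j+N}$, and $\EE|\xi(R)|\leq\mu(R)^{1/2}\lesssim2^{-N}\ell(Q)$. Hence we always have
\begin{equation}\label{crude}
\EE Y_Q\lesssim2^N\ell(Q)^2.
\end{equation}
Let $A=10\sqrt d$, and let $\eta=c_1\,2^{-4N}$, where $c_1>0$ is a small constant. We say that $Q$ is good if $\gamma(z_Q,A\ell(Q))<\eta$, and bad otherwise.

\begin{claim}\label{claimgood}
If $Q$ is good, then $\EE Y_Q\lesssim N^{3/4}\ell(Q)^2$.
\end{claim}

\begin{proof}
We dilate by $1/\ell(Q)$, and we divide the image of $\mu$ by $\ell(Q)^2$ and the image of $\xi$ by $\ell(Q)$. This preserves the AD regularity bounds for $r\leq1$ and the inequality in Lemma \ref{lemmom}(a), which are all that we will use, and it divides $Y_Q$ by $\ell(Q)^2$. So we may assume that $\ell(Q)=1$.

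Let $\pi:Q\to Q$ map each dyadic subcube of side $2^{-N}$ to its center, and put $\tau=\pi_\#(\mu_{|Q})$ and $\zeta=\pi_\#(\xi_{|Q})$. Then $\EE\,\zeta(h)^2\leq\int h^2d\tau$, $\EE\|\zeta\|\lesssim2^N$, and
$$Y_Q=\sup\bigl\{|\zeta(f)|:\ \Lip(f)\leq1,\ f(z_Q)=0\bigr\}.$$
Since $Q$ is good, there is a unit vector $v$ such that
\begin{equation}\label{almostinv}
\Bigl|\int\partial_v\vphi\,d\mu\Bigr|\leq A^3\eta\,\|\nabla^2\vphi\|_\infty\qquad\mbox{for $\vphi\in C_c^\infty(B(z_Q,A))$.}
\end{equation}
Let $V=\R v$ and $\sigma=P_\#(\mu_{|B(z_Q,A)})$, so that $\|\sigma\|\lesssim1$.

We check \eqref{hypupper}. Suppose that $2^{-N}\leq r\leq1$ and $\tau(B(x,r))>0$. Then there is $x'\in E\cap Q$ with $|x-x'|\lesssim r$, and $\tau(B(x,r))\lesssim r^2$. Take $\vphi\in C_c^\infty(B(x',r))$ with $0\leq\vphi\leq1$, $\vphi=1$ on $B(x',r/2)$, and $\|\nabla^2\vphi\|_\infty\lesssim r^{-2}$. The function
$$\Phi(s)=\int\vphi(y-sv)\,d\mu(y),\qquad0\leq s\leq1,$$
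satisfies $\Phi(0)\gtrsim r^2$. By \eqref{almostinv}, $|\Phi'(s)|\lesssim\eta r^{-2}\leq c_1r^2$. So $\Phi(s)\gtrsim r^2$ on $[0,1]$ if $c_1$ is small enough. By Fubini,
$$r^2\lesssim\int_0^1\Phi(s)\,ds\leq2r\,\sigma(B(Px',r)).$$
Thus $\tau(B(x,r))^{1/2}\lesssim r\lesssim\sigma(B(Px,Cr))$, as required. Proposition \ref{propupper}, with $k=1$ and with $N$ in place of $J$, gives $\EE Y_Q\lesssim N^{3/4}+N^{1/2}$.
\end{proof}

It remains to count the bad cubes. Fix an integer $b$ with $2^b\geq2A$. If $Q\in\DD_j$ is bad, then $\gamma(x,2^{b-j})\gtrsim\eta$ for all $x\in B(z_Q,A\ell(Q))$, by \eqref{gammaprop}. These balls have measure $\gtrsim\ell(Q)^2$, and bounded overlap for each $j$. Hence
$$\sum_{0\leq j<J}\ \sum_{Q\in\DD_j\ {\rm bad}}\ell(Q)^2\lesssim\frac1\eta\sum_{0\leq j<J}\int\gamma(x,2^{b-j})\,d\mu(x)\lesssim2^{4N}\bigl(J\,\Gamma_n(\mu)+1\bigr).$$
In \eqref{blocks} we use Claim \ref{claimgood} for the good cubes and \eqref{crude} for the bad ones. We obtain
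$$\EE\|\xi\|_*\lesssim\Bigl(\frac JN+1\Bigr)N^{3/4}+2^{5N}\bigl(J\,\Gamma_n(\mu)+1\bigr).$$
If $\Gamma_n(\mu)\to0$ along a sequence, then $\limsup J^{-1}\EE\|\xi\|_*\lesssim N^{-1/4}$ along that sequence. Since $N$ is arbitrary, (a) follows.

Finally, the last inequality with $N=1$ gives \eqref{general}. The last assertion of the theorem is a consequence of this and of the equivalence of (a) and (b). \qed

\end{document}
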